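\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dv}{\mathrm{div}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Spectral gaps, log-concavity and nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the nodal set of a second Dirichlet eigenfunction of a bounded convex domain in $\R^n$ always reaches the boundary. This establishes Payne's nodal conjecture for convex domains in every dimension $n\ge2$, with no symmetry or regularity assumption. The proof rests on an inequality for the eigenfunctions that attain the spectral gap of a log-concave measure. In high dimension much more is true: the same conclusion holds for every non-trivial eigenfunction of index less than $\exp(c\,n^{1/3}\log n)$. The Euclidean ball shows that this range is optimal, up to the value of the universal constant $c$.
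\end{abstract}

\section{Introduction}

This work grew out of a question about the operator
\[ L=\Delta-\langle\nabla\psi,\nabla\rangle \]
associated with a log-concave probability measure $d\mu=e^{-\psi}dx$. Its spectral gap $\lambda_P(\mu)$ is the reciprocal of the Poincar\'e constant of $\mu$. The size of the gap is now known up to a universal factor, since the Kannan--Lov\'asz--Simonovits conjecture has been proved, see \cite{BKL,BaKa}. Far less is known about the shape of an eigenfunction $f$ which attains the gap. The basic fact, found by Klartag \cite{K} and developed by Barthe and Klartag \cite{BK}, is that\[ \theta(f):=\int\nabla f\,d\mu \]
cannot vanish when the Hessian of $\psi$ is positive definite. If $\mu$ is even, this forces $f$ to be odd, and so the positive and the negative parts of $f$ are mirror images of each other. What remains of this picture when there is no symmetry? We give an answer below. It settles a classical problem on vibrating membranes, which we now describe.

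\medskip
Let $\Omega\subset\R^n$ be a bounded, open, convex set, and let $\Lambda_1<\Lambda_2\le\Lambda_3\le\cdots$ be the eigenvalues of $-\Delta$ in $\Omega$ with Dirichlet boundary conditions. We write $\phi$ for the positive first eigenfunction with $\int\phi^2=1$. By a theorem of Brascamp and Lieb \cite{BL}, the measure $d\mu=\phi^2dx$ is log-concave. If $u$ is a second eigenfunction, then $f=u/\phi$ attains the spectral gap $\lambda_P(\mu)=\Lambda_2-\Lambda_1$. We say that the nodal set of $u$ \emph{reaches the boundary} if the closure of $\{x\in\Omega;\,u(x)=0\}$ intersects $\partial\Omega$.

Payne \cite{P1} conjectured in 1967 that the nodal line of a second eigenfunction of a planar domain is never a closed curve. The question for convex domains, together with its higher-dimensional version, appears in Yau's list \cite[Problem 78]{Y}. In the plane, after work of Payne \cite{P2} and Lin \cite{Lin} on symmetric domains, the convex case was solved by Melas \cite{M} and Alessandrini \cite{A}. Their arguments rely on planar topology. In dimension $n\ge3$, the positive results that we know of require symmetry, as in Damascelli \cite{D}, or thinness, as in Jerison \cite{J} and Freitas and Krej\v{c}i\v{r}\'ik \cite{FK}. Without convexity there are counterexamples in every dimension \cite{HHN,F}, which may be taken simply connected when $n\ge3$ \cite{Ke}. Moreover the closely related hot spots conjecture fails for convex sets of large dimension \cite{dDP}.

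Our first result treats all convex domains. We denote by $\nu$ the outer unit normal, which is defined almost everywhere on $\partial\Omega$, and we set $t_\pm=\max(\pm t,0)$.

\begin{theo}\label{th:payne}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded, open, convex set, and let $u$ be any Dirichlet eigenfunction with eigenvalue $\Lambda_2$. Then the nodal set of $u$ reaches the boundary.

Moreover, the normal derivative of $u$ changes sign. If $\int u^2=1$ and $D$ is the diameter of $\Omega$, then for both choices of sign,
\begin{equation}\label{eq:quant}
\int_{\partial\Omega}(\partial_\nu u)_\pm^2\ \ge\ \frac{\pi^2\sqrt{\Lambda_2-\Lambda_1}}{2D^2}\int_\Omega|u|\,\phi\ >\ 0 .
\end{equation}
\end{theo}

The idea is simple to explain. As in \cite{K,BK}, the Bochner formula shows that one of the derivatives $\partial_if$ has a Rayleigh quotient smaller than $\lambda_P(\mu)$. This does not contradict the Poincar\'e inequality, because $\partial_if$ has a non-zero mean. Instead of removing the mean by subtracting a constant, we remove it by subtracting a multiple of $f_+$. The price to pay is a single cross term. For the measure $\phi^2dx$ this term is a flux through $\partial\Omega$, and it vanishes if the support of $f_+$ stays inside $\Omega$.

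\medskip
When the dimension is large, the conclusion extends far beyond the second eigenfunction. Throughout, $c,C,c_0,\ldots$ denote positive universal constants.

\begin{theo}\label{th:high}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded, open, convex set, and let $k\ge2$. Assume that $\Lambda_k$ has an eigenfunction whose nodal set does not reach the boundary. Then
\[ \Lambda_k\ge\big(1+c_0\,n^{-2/3}\big)\Lambda_1\qquad\text{and}\qquad k\ge\exp\big(c\,n^{1/3}\log n\big). \]
Both bounds are optimal up to the constants: the Euclidean ball has such an eigenfunction with $\Lambda_k\le(1+Cn^{-2/3})\Lambda_1$ and $k\le\exp(Cn^{1/3}\log n)$.
\end{theo}

Section \ref{sec:lc} contains two inequalities for eigenfunctions of general log-concave measures. In Section \ref{sec:convex} we apply the first one and prove Theorem \ref{th:payne}. There we also bound the number of interior nodal domains of higher eigenfunctions, and we treat convex domains of the sphere. The second inequality is used in Section \ref{sec:high}, where Theorem \ref{th:high} is proved. An approximation argument is deferred to the Appendix.

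\section{Eigenfunctions of log-concave measures}\label{sec:lc}

\subsection{The Bochner inequality}

In this section $\Omega\subseteq\R^n$ is open and convex, $\psi:\Omega\to\R$ is smooth and convex, and $d\mu=e^{-\psi}dx$ is a probability measure on $\Omega$. We abbreviate $W=\nabla^2\psi$. The space $H^1(\mu)$ consists of all $h\in H^1_{\rm loc}(\Omega)$ with $h,|\nabla h|\in L^2(\mu)$. We assume that $\mu$ is \emph{regular}, in the following sense:
\begin{enumerate}
\item[(a)] the sets $\{\psi\le t\}$ are compact subsets of $\Omega$;
\item[(b)] there are Lipschitz functions $\chi_j:\Omega\to[0,1]$ with compact support in $\Omega$, such that $\chi_j\to1$ pointwise and $\int|\nabla\chi_j|^2d\mu\to0$.
\end{enumerate}
Both conditions are automatic when $\Omega=\R^n$. By truncating and multiplying by $\chi_j$, we see that every $h\in H^1(\mu)$ is a limit in $H^1(\mu)$ of compactly supported functions, which are non-negative if $h$ is.

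Given $\lambda>0$, we consider on $H^1(\mu)$ the bilinear form
\[ Q(g,h)=\int\big(\langle\nabla g,\nabla h\rangle-\lambda gh\big)\,d\mu,\qquad Q(h):=Q(h,h). \]
A non-zero $f\in H^1(\mu)$ is an eigenfunction with eigenvalue $\lambda$ if $Q(f,h)=0$ for all $h\in H^1(\mu)$. Such a function is smooth in $\Omega$, has mean zero, and solves $Lf=-\lambda f$. Differentiating this equation gives
\begin{equation}\label{eq:commute}
L\partial_if+\lambda\,\partial_if=\langle\nabla\partial_i\psi,\nabla f\rangle .
\end{equation}
The next lemma collects two standard forms of Bochner's inequality. Since we make no assumption on $\partial\Omega$, we give a proof in the Appendix.

\begin{lemma}\label{lem:bochner}
Let $f$ be an eigenfunction with eigenvalue $\lambda$, and set $w=|\nabla f|$. Then $w$ and all the $\partial_if$ belong to $H^1(\mu)$, and
\begin{equation}\label{eq:B1}
\sum_{i=1}^nQ(\partial_if)\le-\int\langle W\nabla f,\nabla f\rangle\,d\mu .
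\end{equation}
Moreover, for every non-negative $h\in H^1(\mu)$,
\begin{equation}\label{eq:B2}
Q(w,h)\le-\int_{\{w>0\}}\frac hw\,\langle W\nabla f,\nabla f\rangle\,d\mu .
\end{equation}
\end{lemma}

\subsection{The first eigenspace}

For an eigenfunction $f$, define the vector $F(f)\in\R^n$ by
\[ F_i(f)=-Q(\partial_if,f_+),\qquad i=1,\ldots,n. \]
When $f_+$ has compact support, (\ref{eq:commute}) shows that $F(f)=\int f_+W\nabla f\,d\mu$. The following proposition strengthens the fact that $\theta(f)\neq0$.

\begin{proposition}\label{prop:first}
Let $f$ be an eigenfunction with eigenvalue $\lambda=\lambda_P(\mu)$. Then
\[ 2\,\langle\theta(f),F(f)\rangle\ \ge\ \int f_+\,d\mu\cdot\int\langle W\nabla f,\nabla f\rangle\,d\mu . \]
\end{proposition}

\begin{proof}
Set $m=\int f_+d\mu>0$, and note that $Q(f_+)=Q(f,f_+)=0$. The function
\[ h_i=\partial_if-\frac{\theta_i(f)}m\,f_+ \]
belongs to $H^1(\mu)$ and has mean zero. By the Poincar\'e inequality,
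\[ 0\le Q(h_i)=Q(\partial_if)+\frac2m\,\theta_i(f)F_i(f). \]
Sum over $i$ and use (\ref{eq:B1}).
\end{proof}

\subsection{A one-sided estimate}

Inequality (\ref{eq:B1}) implies that $\int\langle W\nabla f,\nabla f\rangle d\mu\le\lambda^2\int f^2d\mu$. We shall need to localize this bound to the set $\{f<0\}$, which may carry only a tiny part of the $L^2$-norm of $f$. The next statement holds for every eigenvalue. It may be viewed as an integrated counterpart of the gradient comparison theorems of Kr\"oger \cite{Kr1} and Bakry and Qian \cite{BQ}.

\begin{proposition}\label{prop:onesided}
Let $f$ be an eigenfunction with eigenvalue $\lambda$. Then
\[ \int_{\{f<0\}}\langle W\nabla f,\nabla f\rangle\,d\mu\le53\,\lambda^2\int f_-^2\,d\mu . \]
\end{proposition}

\begin{proof}
By scaling we may assume that $\lambda=1$. All the integrals are with respect to $\mu$. Set $w=|\nabla f|$ and $z=(w-4f)_+\in H^1(\mu)$. We have $Q(z)=Q(w-4f,z)=Q(w,z)$, and $z=w+4f_-\ge w$ on $\{f<0\}$. Hence (\ref{eq:B2}) gives
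\begin{equation}\label{eq:z}
\int|\nabla z|^2+\int_{\{f<0\}}\langle W\nabla f,\nabla f\rangle\le\int z^2 .
\end{equation}
It remains to bound $\int z^2$ in terms of $a:=\int f_-^2$. Since $Q(f_-)=0$, we have $\int_{\{f<0\}}w^2=a$. Therefore
\begin{equation}\label{eq:neg}
\int_{\{f<0\}}z^2\le25a\qquad\text{and}\qquad\int f_-z\le5a .
\end{equation}
Almost everywhere on $\{f=0\}$ we have $w=0$, and so $z=0$.

For the set $\{f>0\}$ we use the test function $\eta=z^2/(z+4f_+)$, with $\eta=0$ where $z=0$. It is a Lipschitz function of $(z,f_+)$, so $\eta\in H^1(\mu)$. On $\{f>0,\,z>0\}$ we have $z+4f_+=w$, and hence
\[ \langle\nabla f,\nabla\eta\rangle=\Big(\frac{2z}w-\frac{z^2}{w^2}\Big)\langle\nabla f,\nabla z\rangle-4\,\frac{z^2}{w^2}\,|\nabla f|^2\le2z|\nabla z|-4z^2 . \]
On $\{f<0\}$ we have $\eta=z$ and $\langle\nabla f,\nabla\eta\rangle\le z|\nabla z|$. On $\{z=0\}$ the gradient of $\eta$ vanishes almost everywhere. Now $Q(f,\eta)=0$, while $\int z|\nabla z|\le\int z^2$ by (\ref{eq:z}). Thus
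\[ -\int f_-z\le\int f\eta=\int\langle\nabla f,\nabla\eta\rangle\le2\int z^2-4\int_{\{f>0\}}z^2 . \]
Together with (\ref{eq:neg}) this yields $2\int_{\{f>0\}}z^2\le55a$. Hence $\int z^2\le53a$, and we conclude by (\ref{eq:z}).
\end{proof}

\section{Application to convex domains}\label{sec:convex}

\subsection{The ground state measure}

From now on $\Omega$ is a bounded, open, convex set of diameter $D$, and
\[ d\mu=\phi^2dx,\qquad\psi=-2\log\phi . \]
Dirichlet eigenfunctions are real-analytic in $\Omega$, and they extend continuously by zero to $\partial\Omega$. They also belong to $H^2(\Omega)$, see \cite[Theorem 3.2.1.2]{G}. We use the Brascamp--Lieb theorem in the quantitative form of Andrews and Clutterbuck \cite[Theorem 1.5]{AC}, which gives
\begin{equation}\label{eq:AC}
W=\nabla^2\psi\ge\frac{2\pi^2}{D^2}\,\mathrm{Id}\qquad\text{in }\Omega .
\end{equation}
It is proved there for smooth, strictly convex domains. It asserts the convexity of $\psi-\pi^2|x|^2/D^2$, so it passes to all convex domains by exhaustion from inside.

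The measure $\mu$ is regular. Condition (a) is clear. For (b) take $\chi_j=\min\{1,(j\phi-1)_+\}$, which satisfies $\int|\nabla\chi_j|^2d\mu\le4\int_{\{\phi\le2/j\}}|\nabla\phi|^2dx\to0$. For compactly supported $h\in H^1(\mu)$, an integration by parts shows that
\[ \int|\nabla h|^2d\mu=\int_\Omega\big(|\nabla(\phi h)|^2-\Lambda_1(\phi h)^2\big)\,dx . \]
By density, $h\mapsto\phi h$ is an isomorphism from $H^1(\mu)$ onto $H^1_0(\Omega)$, and the identity holds on all of $H^1(\mu)$. This is the classical ground state transformation, see e.g. \cite{SWYY}. Thus $u$ is a Dirichlet eigenfunction with eigenvalue $\Lambda>\Lambda_1$ if and only if $f=u/\phi$ is an eigenfunction for $\mu$ with eigenvalue $\lambda=\Lambda-\Lambda_1$. In this case
\begin{equation}\label{eq:Qflat}
Q(g,h)=\int_\Omega\big(\langle\nabla(\phi g),\nabla(\phi h)\rangle-\Lambda\,\phi^2gh\big)\,dx .
\end{equation}

One property distinguishes $\mu$ from a general log-concave measure. Since $\partial_i\phi$ solves the same equation as $\phi$,
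\begin{equation}\label{eq:divfree}
\dv\big(\phi^2\,\nabla\partial_i\psi\big)=-2\big(\phi\,\Delta\partial_i\phi-\partial_i\phi\,\Delta\phi\big)=0 .
\end{equation}
In other words, the rows of the matrix $\phi^2W$ are divergence-free. This is a form of Rellich's identity \cite{R} for translations.

\subsection{Interior nodal domains}

A nodal domain of $u$ is a connected component of $\{u\ne0\}$. We call it \emph{interior} if its closure is contained in $\Omega$. Courant's theorem allows an eigenfunction of index $k$ to have $k-1$ interior nodal domains. On a convex set there is always one less.

\begin{theo}\label{th:count}
For $k\ge2$, an eigenfunction $u$ with eigenvalue $\Lambda_k$ has at most $k-2$ interior nodal domains.
\end{theo}

\begin{proof}
Set $f=u/\phi$ and $\lambda=\Lambda_k-\Lambda_1$. By (\ref{eq:B1}) and (\ref{eq:AC}), there is an index $i$ with $Q(\partial_if)<0$. Suppose that $U_1,\ldots,U_{k-1}$ are distinct interior nodal domains, and let $v_j=f1_{U_j}$. These functions are Lipschitz, with compact support in $\Omega$. We have $Q(v_j)=Q(f,v_j)=0$, and clearly $Q(v_j,v_l)=0$ for $j\neq l$. Moreover, by (\ref{eq:commute}) and (\ref{eq:divfree}),
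\begin{equation}\label{eq:cross}
Q(\partial_if,v_j)=-\int v_j\,\langle\nabla\partial_i\psi,\nabla f\rangle\,d\mu=-\frac12\int_\Omega\big\langle\phi^2\nabla\partial_i\psi,\nabla(v_j^2)\big\rangle\,dx=0 .
\end{equation}
Choose coefficients $a_0,\ldots,a_{k-1}$, not all zero, so that with $h=a_0\,\partial_if+\sum_ja_jv_j$ the function $\phi h$ is orthogonal to the first $k-1$ Dirichlet eigenfunctions. By (\ref{eq:Qflat}) and the variational characterization of $\Lambda_k$,
\[ 0\le Q(h)=a_0^2\,Q(\partial_if). \]
Hence $a_0=0$ and $Q(h)=0$. So $\phi h$ is a non-zero minimizer in this variational problem, that is, an eigenfunction. But it has compact support in $\Omega$, which contradicts analyticity.
\end{proof}

The link with Payne's conjecture is the following observation. Let $n\ge2$, let $u$ be an eigenfunction orthogonal to $\phi$, and suppose that its nodal set does not reach the boundary. Then the nodal set lies in a compact homothetic copy $K\subset\Omega$ of $\overline\Omega$. Since $\Omega\setminus K$ is connected, $u$ has a constant sign there. Replacing $u$ by $-u$ if necessary, we find that
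\begin{equation}\label{eq:compact}
u_-\not\equiv0\quad\text{and}\quad u_-\text{ has compact support in }\Omega .
\end{equation}
In particular $u$ has an interior nodal domain. Thus the case $k=2$ of Theorem \ref{th:count} proves the first assertion of Theorem \ref{th:payne}.

\subsection{The flux through the boundary}

For the second assertion we compute the vector $F(f)$ in general. Since $u\in H^2(\Omega)\cap H^1_0(\Omega)$, the gradient of $u$ has a trace in $L^2(\partial\Omega)$, which equals $(\partial_\nu u)\,\nu$.

\begin{lemma}\label{lem:flux}
Let $u$ be a Dirichlet eigenfunction with eigenvalue $\Lambda>\Lambda_1$, and let $f=u/\phi$. Then
\[ F(f)=\int_{\partial\Omega}(\partial_\nu u)_-^2\;\nu . \]
\end{lemma}

\begin{proof}
Write $\phi\nabla f=\nabla u-V$, where $V=u\nabla\log\phi$. By Lemma \ref{lem:bochner}, the components of $\phi\nabla f$ lie in $H^1_0(\Omega)$. Hence $V\in H^1(\Omega;\R^n)$, and its trace is $(\partial_\nu u)\nu$. The field $V^+=u_+\nabla\log\phi$ is locally Lipschitz, and its derivative is $1_{\{u>0\}}\nabla V$ almost everywhere. So $V^+\in H^1(\Omega;\R^n)$ as well. By (\ref{eq:Qflat}), $F_i(f)=I_2-I_1$, where
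\[ I_1=\int_{\{u>0\}}\big(\langle\nabla\partial_iu,\nabla u\rangle-\Lambda u\,\partial_iu\big)\,dx,\qquad
I_2=\int_\Omega\big(\langle\nabla V_i^+,\nabla u\rangle-\Lambda uV_i^+\big)\,dx . \]

We claim that $I_1=0$. Let $G:\R\to[0,1]$ be smooth and equal to zero on $(-\infty,\eps]$, for some $\eps>0$. Then $G(u)$ has compact support in $\Omega$, and $\int uG(u)\,\partial_iu\,dx=0$. We integrate $J=\int G(u)\langle\nabla\partial_iu,\nabla u\rangle\,dx$ by parts in two ways:
\begin{align*}
J&=\frac12\int G(u)\,\partial_i|\nabla u|^2\,dx=-\frac12\int G'(u)\,\partial_iu\,|\nabla u|^2\,dx,\\
J&=-\int\partial_iu\;\dv\big(G(u)\nabla u\big)\,dx=-\int G'(u)\,\partial_iu\,|\nabla u|^2\,dx .
\end{align*}
Hence $J=0$. Letting $G$ increase to $1_{(0,\infty)}$ proves the claim.

By Green's formula, $I_2=\int_{\partial\Omega}V_i^+\,\partial_\nu u$, and it remains to identify the trace of $V^+$. Choose a ball $B(x_0,r)$ on which $\phi>\frac12\max\phi$. If $\phi(x)\le\frac12\max\phi$, the concavity of $\log\phi$ shows that $\langle\nabla\phi(x),y-x\rangle\ge0$ for all $y$ in this ball. That is, $\langle\nabla\phi(x),x_0-x\rangle\ge r|\nabla\phi(x)|$. Therefore, near the boundary,
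\[ r|V^+|\le\langle V,x_0-x\rangle_+\qquad\text{and}\qquad r|V-V^+|\le\langle V,x_0-x\rangle_- . \]
These inequalities pass to the traces. On $\partial\Omega$ we have $\langle V,x_0-x\rangle=-\partial_\nu u\,\langle\nu,x-x_0\rangle$, and $\langle\nu,x-x_0\rangle>0$. So the trace of $V^+$ is zero where $\partial_\nu u\ge0$, and it is $(\partial_\nu u)\nu$ where $\partial_\nu u\le0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:payne}]
Only (\ref{eq:quant}) remains to be proved. Let $f=u/\phi$ and $\lambda=\Lambda_2-\Lambda_1=\lambda_P(\mu)$. Then
\[ |\theta(f)|^2\le\int|\nabla f|^2d\mu=\lambda\qquad\text{and}\qquad\int f_+\,d\mu=\frac12\int_\Omega|u|\,\phi\,dx . \]
Proposition \ref{prop:first} and (\ref{eq:AC}) give
\[ 2\sqrt\lambda\,|F(f)|\ge\frac12\int_\Omega|u|\,\phi\,dx\cdot\frac{2\pi^2}{D^2}\,\lambda . \]
By Lemma \ref{lem:flux}, $|F(f)|\le\int_{\partial\Omega}(\partial_\nu u)_-^2$. This is (\ref{eq:quant}) for one sign, and the other follows by considering $-u$.
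\end{proof}

\begin{rem}
The proof also indicates where each sign is to be found. With $\theta=\theta(f)$, it shows that
\[ \int_{\partial\Omega}(\partial_\nu u)_-^2\,\langle\nu,\theta\rangle>0>\int_{\partial\Omega}(\partial_\nu u)_+^2\,\langle\nu,\theta\rangle . \]
So the positive nodal domain meets the part of the boundary that faces the direction $\theta$, and the negative one meets the part that faces $-\theta$. This is the substitute for oddness that we were looking for.
\end{rem}

\subsection{Spherical domains}

On the sphere, rotations play the role of translations.

\begin{theo}\label{th:sphere}
Let $n\ge2$, and let $\Omega\subset S^n$ be a convex domain whose boundary is smooth and has a positive definite second fundamental form. For $k\geq2$, a Dirichlet eigenfunction with eigenvalue $\Lambda_k$ has at most $k-2$ interior nodal domains. In particular, the nodal set of any second eigenfunction reaches the boundary.
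\end{theo}

\begin{proof}
We keep the notation $\phi,\psi,\mu,f,Q$. The ground state $\phi$ is log-concave, by a theorem of Lee and Wang \cite{LW}, see also \cite{SWW}. By Hopf's lemma $\partial_\nu\phi<0$, so $f=u/\phi$ is smooth up to the boundary. The matrix $W=2\phi^{-2}\nabla\phi\otimes\nabla\phi-2\phi^{-1}\nabla^2\phi$ is positive definite near $\partial\Omega$, because $-\nabla^2\phi$ is positive definite on the tangent spaces of $\partial\Omega$. As $f$ is analytic and non-constant, $\int\langle W\nabla f,\nabla f\rangle d\mu>0$.

Let $K$ range over the Killing fields $x_i\partial_j-x_j\partial_i$ for $1\le i<j\le n+1$. They commute with $\Delta$, so the analogues of (\ref{eq:commute}) and (\ref{eq:divfree}) hold:
\[ L(Kf)+\lambda Kf=\langle\nabla(K\psi),\nabla f\rangle,\qquad\dv\big(\phi^2\nabla(K\psi)\big)=0 . \]
Moreover $\sum_K(Kf)\langle\nabla(K\psi),\nabla f\rangle=\langle W\nabla f,\nabla f\rangle$. Indeed, the left-hand side does not depend on the orthonormal basis of $\R^{n+1}$, so it suffices to check this at the point $e_{n+1}$. At that point the fields with $j=n+1$ form an orthonormal frame with vanishing covariant derivatives, and the other fields vanish. We integrate by parts, with no boundary term since $\phi^2=0$ on $\partial\Omega$, and obtain
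\[ \sum_KQ(Kf)=-\int\langle W\nabla f,\nabla f\rangle\,d\mu<0 . \]
Pick $K$ with $Q(Kf)<0$, and repeat the proof of Theorem \ref{th:count} with $Kf$ in place of $\partial_if$. The last assertion follows since a collar of $\partial\Omega$ is connected.
\end{proof}

\section{High dimensions}\label{sec:high}

We return to convex domains in $\R^n$. Proposition \ref{prop:onesided} bounds the integral of $\langle W\nabla f_-,\nabla f_-\rangle$ from above. We now bound it from below when $f_-$ has compact support. We then count the eigenvalues that are close to $\Lambda_1$.

\subsection{A Hardy-type inequality}

Because the density of $\mu$ vanishes on $\partial\Omega$, a compactly supported function may have an arbitrarily small Rayleigh quotient. The next lemma shows that it must then pay a large price in terms of $W$.

\begin{lemma}\label{lem:hardy}
Assume that $\Lambda_1=1$, and set $\delta=n^{-1/3}/10$. Let $g$ be a Lipschitz function with compact support in $\Omega$, such that $\int g^2d\mu=1$ and $\int|\nabla g|^2d\mu\le\delta^2$. Then
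\[ \int\langle W\nabla g,\nabla g\rangle\,d\mu\ge\frac{\delta^4}{72\pi^2} . \]
\end{lemma}

\begin{proof}
We use the notation
\[ P=\nabla\log\phi,\qquad p=|P|,\qquad e=P/p,\qquad\Sigma=-\nabla P=W/2,\qquad s=\langle\Sigma e,e\rangle . \]
The field $P$ vanishes at a single point, which plays no role. From the equation $\Delta\phi=-\phi$ we get
\[ \Tr\,\Sigma=1+p^2,\qquad\dv(\phi^2P)=\phi^2(p^2-1), \]
and we also have $\nabla p=-\Sigma e$. Write $\E$ for integration with respect to the probability measure $g^2d\mu$, and set
\[ Y=\E(p-1)^2,\qquad Z=\E s,\qquad H=\int\langle\Sigma\nabla g,\nabla g\rangle\,d\mu . \]
We have to show that $H\ge\delta^4/(144\pi^2)$.

\smallskip
We first control the fluctuations of $p$. Let $b(p)=(p-1)/(p+1)$. Then $p\,b'(p)\le1/2$ and $|b(p)P|\le|p-1|$, while
\[ \dv\big(\phi^2b(p)P\big)=\phi^2\big[(p-1)^2-p\,b'(p)\,s\big] . \]
Multiply by $g^2$ and integrate by parts. This gives $Y\le Z/2+2\delta\sqrt Y\le Z/2+Y/2+2\delta^2$, that is,
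\begin{equation}\label{eq:Y}
Y\le Z+4\delta^2 .
\end{equation}

Next, consider the function
\[ A(p)=\int_0^p\frac{\delta^2}{\delta^2+(t-1)^2}\,dt\le\pi\delta \]
and the locally Lipschitz vector field $X=-A(p)e$. The Jacobian matrix of $X$ is $B\Sigma$, where
\[ B=A'(p)\,e\otimes e+\frac{A(p)}p\,(\mathrm{Id}-e\otimes e)\ge0 . \]
By (\ref{eq:divfree}), $\dv(\phi^2\Sigma X)=\phi^2\,\Tr(\Sigma B\Sigma)$. Integrating by parts and applying the Cauchy--Schwarz inequality for the form $\Sigma$, we get
\begin{equation}\label{eq:M}
M:=\E\,\Tr(\Sigma B\Sigma)=-2\int g\,\langle\Sigma X,\nabla g\rangle\,d\mu\le2\pi\delta\sqrt{ZH} .
\end{equation}
We now bound $M$ from below, distinguishing two cases.

\smallskip
Suppose that $Z\ge\delta^2$. We use that $\Tr(\Sigma B\Sigma)\ge A'(p)|\Sigma e|^2\ge A'(p)s^2$. By the Cauchy--Schwarz inequality and (\ref{eq:Y}),
\[ M\ge\frac{Z^2}{\E\,[1/A'(p)]}=\frac{\delta^2Z^2}{\delta^2+Y}\ge\frac{\delta^2Z}6 . \]
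Then (\ref{eq:M}) gives $H\ge\delta^2Z/(144\pi^2)\ge\delta^4/(144\pi^2)$.

\smallskip
Suppose that $Z<\delta^2$. Then $Y\le5\delta^2$, so the set $\{|p-1|\le4\delta\}$ has measure at least $11/16$ with respect to $g^2d\mu$. On this set $p\le1.4$ and $A'(p)\ge1/17$. Integrating over $[1-5\delta,1-4\delta]$, we also see that $A(p)\ge\delta/26$ there. Hence $B\ge(\delta/37)\,\mathrm{Id}$ on this set. Everywhere in $\Omega$,
\[ \Tr(\Sigma^2)\ge\frac{(\Tr\,\Sigma)^2}n\ge\frac1n=1000\,\delta^3 . \]
Therefore $M\ge\delta^4$, and (\ref{eq:M}) gives $H\ge\delta^4/(4\pi^2)$.
\end{proof}

\subsection{Counting the low eigenvalues}

The universal inequality of Cheng and Yang \cite{CY}, namely $\Lambda_{k+1}\le(1+4/n)k^{2/n}\Lambda_1$, would suffice for the bound $k\ge\exp(cn^{1/3})$ in Theorem \ref{th:high}. Log-concavity provides the missing logarithm. We use an averaging argument in the spirit of Kr\"oger \cite{Kr2}, with tensor powers as test functions.

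\begin{lemma}\label{lem:many}
For every integer $\ell\ge1$, the number of Dirichlet eigenvalues of $\Omega$ that do not exceed $(1+C_1\ell/n)\Lambda_1$, counted with multiplicity, is at least $c\,\big(n/(C\ell^2)\big)^\ell$.
\end{lemma}

\begin{proof}
Let $x_*$ be the barycenter of $\mu$ and let $R=\mathrm{Cov}(\mu)^{-1/2}$. We recall the Cram\'er--Rao bound. Integration by parts and the Cauchy--Schwarz inequality give
\[ \Tr\,R^2=-2\int_\Omega\big\langle R^2(x-x_*),\phi\nabla\phi\big\rangle\,dx\le2\sqrt{\Tr\,R^2\cdot\Lambda_1}, \]
so that $\Tr\,R^2\le4\Lambda_1$.

Under $\mu$, the vector $y=R(x-x_*)$ is isotropic and log-concave. By Borell's lemma (see \cite[Section 2.4]{BGVV}), $\|\langle y,v\rangle\|_{L^q(\mu)}\le Cq$ for all unit vectors $v$ and all $q\ge2$. In particular $\int|y|^4d\mu\le Cn^2$. The Paley--Zygmund inequality then shows that $\mu(|y|\ge\sqrt n/2)\ge c_1$. Define the Lipschitz map
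\[ \Phi(x)=\chi(|y|)\,\Big(\frac y{|y|}\Big)^{\otimes\ell}\in(\R^n)^{\otimes\ell},\qquad\text{where }\ \chi(t)=\min\Big\{1,\Big(\frac{4t}{\sqrt n}-1\Big)_+\Big\} . \]
Then $m:=\int|\Phi|^2d\mu\ge c_1$. As a function of $y$, the derivative of $\Phi$ in a direction $v$ has squared norm at most $16\ell|v|^2/n$. Hence, summing over the coordinates $\Phi_\alpha$ of $\Phi$,
\[ \sum_\alpha|\nabla\Phi_\alpha|^2\le\frac{16\ell}n\,\Tr\,R^2\le\frac{64\ell}n\,\Lambda_1 . \]

Let $T$ be the non-negative operator on $L^2(\mu)$ with kernel $\langle\Phi(x),\Phi(x')\rangle$. Its trace is $m$. Since $\Phi$ vanishes where $|y|\le\sqrt n/4$, and with $y'=R(x'-x_*)$,
\[ \Tr\,T^2\le\Big(\frac{16}n\Big)^\ell\iint\Big\langle y,\frac{y'}{|y'|}\Big\rangle^{2\ell}d\mu(x)\,d\mu(x')\le\Big(\frac{C\ell^2}n\Big)^\ell . \]
Let $\Pi$ be the spectral projection of $-L$ on $[0,\gamma]$, where $\gamma=128\ell\Lambda_1/(c_1n)$. Then
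\[ m-\Tr(T\Pi)=\sum_\alpha\|\Phi_\alpha-\Pi\Phi_\alpha\|_{L^2(\mu)}^2\le\frac1\gamma\sum_\alpha\int|\nabla\Phi_\alpha|^2d\mu\le\frac m2 . \]
Consequently $m^2/4\le(\Tr(T\Pi))^2\le\mathrm{rank}\,\Pi\cdot\Tr\,T^2$. The rank of $\Pi$ is the number of Dirichlet eigenvalues that do not exceed $\Lambda_1+\gamma$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:high}}

By scaling we may assume that $\Lambda_1=1$. Let $u$ be the given eigenfunction, and set $f=u/\phi$ and $\lambda=\Lambda_k-1$. We may assume that (\ref{eq:compact}) holds and that $\int f_-^2d\mu=1$. Then $g=f_-$ is Lipschitz with compact support, and $\int|\nabla g|^2d\mu=\lambda$. Either $\lambda>\delta^2$, or Lemma \ref{lem:hardy} and Proposition \ref{prop:onesided} give
\[ \frac{\delta^4}{72\pi^2}\le\int\langle W\nabla g,\nabla g\rangle\,d\mu\le53\lambda^2 . \]
In both cases $\lambda\ge\delta^2/200$. This is the first inequality of the theorem, with $c_0=1/20000$.

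For the second one, let $\ell=\lfloor c_2n^{1/3}\rfloor$, where $c_2=c_0/(2C_1)$. Then $(1+C_1\ell/n)\Lambda_1<\Lambda_k$. If $n$ exceeds a universal constant, then $\ell\ge1$ and Lemma \ref{lem:many} shows that
\[ k\ge c\,\big(c\,n^{1/3}\big)^\ell\ge\exp\big(c'n^{1/3}\log n\big) . \]
For the remaining values of $n$ it suffices to decrease $c'$, since $k\ge2$.

\medskip
Finally, let $\Omega$ be the unit ball and let $\alpha=n/2-1$. Its eigenvalues are the numbers $j_{\alpha+\ell,m}^2$, where $j_{\beta,m}$ is the $m$-th positive zero of the Bessel function $J_\beta$, and $\ell\ge0$ is the degree of a spherical harmonic. We use the classical facts that $j_{\beta,m}$ increases with $\beta$, that $j_{\beta,1}>\beta$, and that $j_{\beta,2}\le\beta+C(1+\beta)^{1/3}$, see \cite[Chapter XV]{W}.

The second radial eigenfunction has eigenvalue $j_{\alpha,2}^2$, and its nodal set is a sphere inside $\Omega$. We have $j_{\alpha,2}^2/j_{\alpha,1}^2\le1+Cn^{-2/3}$. Any smaller eigenvalue has $m=1$ and $\alpha+\ell<j_{\alpha,2}$, so that $\ell\le Cn^{1/3}$. The number of such eigenvalues is therefore at most the dimension of the space of polynomials of degree at most $Cn^{1/3}$, which is at most $(n+1)^{Cn^{1/3}}$. This completes the proof. \qed

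\section{Appendix: proof of Lemma \ref{lem:bochner}}

Choose numbers $t_j>\min\psi$ that increase to infinity. By condition (a), the sets $\Omega_j=\{\psi<t_j\}$ are convex, have compact closure in $\Omega$, and exhaust $\Omega$. Their boundaries are smooth, since $\nabla\psi$ vanishes only where $\psi$ is minimal. Let $f_j\in C^\infty(\overline{\Omega_j})$ solve the Neumann problem
\[ f_j-Lf_j=(1+\lambda)f\quad\text{in }\Omega_j,\qquad\partial_\nu f_j=0\quad\text{on }\partial\Omega_j . \]
In the weighted Reilly formula (see e.g. \cite{KM}) the boundary term is non-negative, because $\Omega_j$ is convex. Hence
\begin{equation}\label{eq:reilly}
\int_{\Omega_j}\big(\|\nabla^2f_j\|_{HS}^2+\langle W\nabla f_j,\nabla f_j\rangle\big)\,d\mu\le\int_{\Omega_j}(Lf_j)^2\,d\mu .
\end{equation}

For every $h\in H^1(\Omega_j)$ we have
\begin{equation}\label{eq:weak}
\int_{\Omega_j}\big(f_jh+\langle\nabla f_j,\nabla h\rangle\big)\,d\mu=(1+\lambda)\int_{\Omega_j}fh\,d\mu .
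\end{equation}
Extend $f_j$ and $\nabla f_j$ by zero outside $\Omega_j$. Taking $h=f_j$ shows that they are bounded in $L^2(\mu)$. Any weak limit point is of the form $(\bar f,\nabla\bar f)$ with $\bar f\in H^1(\mu)$. By (\ref{eq:weak}), the function $\bar f$ has the same $H^1(\mu)$-scalar product as $f$ with every $h\in H^1(\mu)$. So $\bar f=f$. Using (\ref{eq:weak}) with $h=f_j$ once more, we see that the norms converge, and so the convergence is strong.

Consequently the right-hand side of (\ref{eq:reilly}), in which $Lf_j=f_j-(1+\lambda)f$, tends to $\lambda^2\int f^2d\mu=\lambda\int|\nabla f|^2d\mu$. By lower semicontinuity on each compact subset of $\Omega$,
\[ \int\big(\|\nabla^2f\|_{HS}^2+\langle W\nabla f,\nabla f\rangle\big)\,d\mu\le\lambda\int|\nabla f|^2d\mu . \]
This shows that $\partial_if$ and $w$ belong to $H^1(\mu)$, and it proves (\ref{eq:B1}).

\medskip
For (\ref{eq:B2}), set $w_\eps=\sqrt{w^2+\eps^2}$. By (\ref{eq:commute}),
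\[ \tfrac12L(w^2)=\|\nabla^2f\|_{HS}^2+\langle W\nabla f,\nabla f\rangle-\lambda w^2 . \]
Since $|\nabla w_\eps|\le\|\nabla^2f\|_{HS}$, it follows that
\[ Lw_\eps\ge\frac{\langle W\nabla f,\nabla f\rangle-\lambda w^2}{w_\eps} . \]
Multiply by a non-negative, compactly supported $h\in H^1(\mu)$, integrate by parts, and let $\eps\to0$. This gives (\ref{eq:B2}) for such $h$. The general case follows from condition (b) and Fatou's lemma. \qed

\end{document}
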